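\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{challenge}{Challenge}
\surroundwithmdframed{challenge}
\newtheorem*{remark*}{Remark}

\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\lp}{\mathsf{LP}}
\newcommand{\LOCAL}{\mathsf{LOCAL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
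\newcommand{\RS}{\mathsf{RS}}

\title{Almost Tight Lower Bounds for Sublinear Set Cover\\ via Noisy Constraint Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much of a set cover instance must be read in order to approximate it. The best Local Computation Algorithm (LCA), due to Mitrovi\'c, Ramachandran, Rubinfeld, and Singhal, makes $2^{O(\log\Delta\cdot\log f)}$ probes, where $\Delta$ bounds the set sizes and $f$ the element frequencies. On an input of size $N$ this is $N^{o(1)}$ as long as $\log\Delta\cdot\log f=o(\log N)$. We show that slightly beyond this range, estimating the optimum takes $N^{1-o(1)}$ probes, and so does answering a single LCA query. The bound $N^{1-o(1)}$ holds for every approximation factor $N^{o(1)}$, on instances with $\Delta,f=N^{o(1)}$.

For general instances with $n$ elements and $n^{\Omega(1)}\le m\le n^2$ sets, we deduce a lower bound of $n^{1-o(1)}\sqrt m$ probes. This matches the algorithms of Indyk, Mahabadi, Rubinfeld, Vakilian, and Yodpinyanee [SODA '18]. In particular, the probe complexity of $O(\log n)$-approximating minimum dominating set is $n^{3/2\pm o(1)}$. A simpler form of our construction shows that $p$-pass streaming algorithms with a polylogarithmic approximation factor need $\tilde\Omega(mn^{1/p})$ space.

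Our main tool is a \emph{noisy chain} of Reed--Solomon constraints. An algorithm can tell a true constraint from noise only after it has learned several of its variables, even if it sees many cycles of the input.
\end{abstract}

\section{Introduction}

When an input is too large to read, one can still hope to learn the value of a good solution, or a requested piece of it. Sublinear estimators do the former. Local Computation Algorithms (LCAs)~\cite{RTVX11,ARVX12} do the latter. Both are charged for the number of \emph{probes} they make to the input. For maximal independent set, matching, and vertex cover, there are such algorithms whose cost is polynomial in the maximum degree and at most polylogarithmic in the size of the graph~\cite{YYI09,KMNT20,Beh21,Gha22}.

This paper is about set cover. An instance has $n$ elements and $m$ sets, and $\opt$ is the least number of sets that together contain all elements. We write $\Delta$ for the largest set size, $f$ for the largest number of sets containing one element, and $N$ for the input size, that is, the sum of the set sizes.

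\paragraph{Algorithms for sparse instances.}
Simulating the distributed algorithm of Kuhn, Moscibroda, and Wattenhofer~\cite{KMW06} in the manner of Parnas and Ron~\cite{PR07} gives an $O(\log\Delta)$-approximation at a cost that depends only on $\Delta$ and $f$. Further algorithms of this kind appear in~\cite{NO08,YYI09,GMRV20}. The best bound is $2^{O(\log\Delta\cdot\log f)}$, obtained recently by Mitrovi\'c, Ramachandran, Rubinfeld, and Singhal~\cite{MRRS26}.

That bound already exceeds the input size when $\Delta=f=2^{C\sqrt{\log N}}$, although such instances are very sparse. The authors of~\cite{MRRS26} ask whether $\poly(\Delta,f)$ probes suffice. They also point out that set cover has $O(\log N)$-round $\LOCAL$ algorithms~\cite{KMW16}, which no known technique turns into sublinear ones. Even a bound of $\poly(\Delta,f)\cdot N^{0.99}$ would be a large improvement in this range.

\paragraph{Algorithms for general instances.}
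Indyk, Mahabadi, Rubinfeld, Vakilian, and Yodpinyanee~\cite{IMRVY18} placed no restriction on $\Delta$ and $f$. With $k=\opt$, they find an $\alpha$-approximate cover using $\tilde O(m(n/k)^{1/(\alpha-1)}+nk)$ probes, and a $(1+\varepsilon)$-approximate cover using $\tilde O(mn/(k\varepsilon^2))$ probes. Running the two side by side gives an $O(\log n)$-approximation with
\begin{equation}\label{eq:upper}
\tilde O\bigl(\min\{m+nk,\ mn/k\}\bigr)\ \le\ \tilde O(m+n\sqrt m)
\end{equation}
probes. For approximation factors of $\log n$ or more, we know of no earlier lower bound polynomially larger than $m+n$. For vertex cover, a number of probes nearly linear in the number of sets does suffice to estimate the optimum within $2+\varepsilon$~\cite{Beh21}. Both lines of work lead to one question:
\begin{center}
\emph{How much of a set cover instance must be read to match the guarantee of the greedy algorithm?}
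\end{center}
We answer it up to subpolynomial factors. Sparse instances can require $N^{1-o(1)}$ probes, and for general instances~\eqref{eq:upper} is optimal whenever $m\le nk$ and $k=n^{\Omega(1)}$. Both statements hold for much weaker approximation factors, and even if only the value of the optimum is wanted.

\paragraph{Open problems.}
For a logarithmic approximation factor, our probe bounds lose a factor $2^{O(\sqrt{\log n\log\log n})}$. We do not know whether this can be made polylogarithmic, or what the complexity is for approximation factors $n^{\Omega(1)}$. In the streaming model, the space complexity is now known to be $mn^{\Theta(1/p)}$, but the constant in the exponent remains open.

\subsection{Overview of our results and approach}

An \emph{$\alpha$-estimator} is a randomized algorithm that, with probability at least $2/3$, outputs a number between the fractional optimum and $\alpha\cdot\opt$. It may use degree, adjacency-list, and membership probes. Throughout, $\alpha\ge1$ and
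\[
\lambda(n)=\sqrt{\log n\cdot\log(\alpha\log n)} .
\]
Note that $2^{O(\lambda(n))}=n^{o(1)}$ whenever $\alpha=n^{o(1)}$.

\begin{theorem}\label{thm:sparse}
Let $\alpha=N^{o(1)}$. Every $\alpha$-estimator for set cover makes $N/2^{O(\lambda(N))}$ probes on some instance of size at most $N$ with $\Delta,f\le 2^{O(\lambda(N))}$.
\end{theorem}

\begin{corollary}\label{cor:lca}
The same bound holds for the number of probes per query of any LCA whose cover is $\alpha$-approximate in expectation.
\end{corollary}

Thus no algorithm makes $\poly(\Delta,f)\cdot N^{1-\varepsilon}$ probes, for any $\varepsilon>0$. For $\alpha=O(\log N)$ our instances have $\log\Delta\cdot\log f=O(\log N\log\log N)$. Together with~\cite{MRRS26}, this shows that the complexity rises from $N^{o(1)}$ to $N^{1-o(1)}$ as $\log\Delta\cdot\log f$ goes from $o(\log N)$ to $O(\log N\log\log N)$.

\begin{theorem}\label{thm:dense}
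Let $\alpha=n^{o(1)}$ and $n^{\Omega(1)}\le k\le\min\{m,n\}$. Every $\alpha$-estimator for instances with at most $n$ elements and at most $m$ sets makes
\[
\min\{nk,\ mn/k\}\big/2^{O(\lambda(n))}
\]
probes, even under the promise that $k/2^{O(\lambda(n))}\le\opt\le k$.
\end{theorem}

\begin{corollary}\label{cor:tight}
Let $C\log n\le\alpha\le n^{o(1)}$ for a large enough constant $C$. For $n^{\Omega(1)}\le m\le n^2$, the probe complexity of $\alpha$-approximating set cover is $n^{1\pm o(1)}\sqrt m$. For minimum dominating set in $n$-vertex graphs it is $n^{3/2\pm o(1)}$.
\end{corollary}

Our last result concerns algorithms that read the sets as a stream. Har-Peled, Indyk, Mahabadi, and Vakilian~\cite{HIMV16} obtain an $O(p\log n)$-approximation in $O(p)$ passes and $\tilde O(mn^{1/p})$ space when $m\ge n$. They show that this trade-off is necessary for exact algorithms. We show that it is necessary for their own approximation factor, and for much larger ones.

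\begin{theorem}\label{thm:stream}
Let $\beta=\alpha(p+1)\log m$, and suppose that $2\beta\le\min\{m/4,\ n^{1/(p+1)}\}$. Every $p$-pass streaming $\alpha$-estimator for instances with at most $n$ elements and at most $m$ sets uses
\[
\Omega\!\left(\frac{m\,n^{1/p}}{p^4\,\beta^{1+1/p}}\right)
\]
bits of memory.
\end{theorem}

\begin{corollary}\label{cor:semi}
Approximating minimum dominating set within $\poly\log n$ in an edge stream, using $n\,\poly\log n$ bits of memory, takes $\Omega(\log n/\log\log n)$ passes.
\end{corollary}

\subsubsection{Organization of the paper}
Section~\ref{sec:warmup} introduces our basic gadget and proves Theorem~\ref{thm:stream}. Section~\ref{sec:chain} is the core of the paper. It proves an almost linear query lower bound for a problem about noisy constraints. Section~\ref{sec:sparse} encodes that problem as set cover, and Section~\ref{sec:dense} extends the bound to general instances. The corollaries are proved in Section~\ref{sec:cor}.

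\subsubsection{Starting point: sets that pass on a message (Section~\ref{sec:warmup})}
Our elements are pairs $(\omega,\sigma)$, where $\omega$ is a \emph{token} and $\sigma$ is a short string. Each token has a secret string, and the corresponding element is \emph{marked}. A set predicts one secret symbol for each of several tokens, and announces the next symbol of each. It contains the elements that agree with the prediction and disagree with the announcement.

Call a set correct if its predictions and announcements are all true. Every unmarked element has a first wrong symbol, so the correct sets cover all unmarked elements. A set whose predictions are mostly false contains few marked elements. The optimum is therefore small exactly when a final family of sets happens to cover the marked elements. To decide this, an algorithm seems to have to follow the announcements from the first symbol to the last.

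\subsubsection{Noisy constraints (Sections~\ref{sec:chain} and~\ref{sec:sparse})}
To make each step expensive, we hide the correct sets among many random ones. However, an algorithm with $N^{0.99}$ probes does not have to proceed step by step. It sees many cycles, and it can add up weak correlations over a large part of the input.

\begin{challenge}
Hide the correct sets from an algorithm whose view is far from being a tree.
\end{challenge}

We remove the weak correlations altogether. The secret symbols are variables, arranged in layers. A constraint involves two consecutive layers. If it is \emph{live}, it shows the values of its variables plus a random Reed--Solomon codeword. Otherwise it shows noise. The constraints form an expander, so what they show is \emph{exactly} uniform, except for constraints with several variables already known. By expansion again, there are no more such constraints than known variables, and only a small fraction of them are live. Hence the number of known variables drops geometrically from the two outer layers inward. The answer depends only on the middle of the chain, which the algorithm is unlikely to reach.

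\subsubsection{Scattering the elements (Section~\ref{sec:dense})}
For Theorem~\ref{thm:dense} we start from a sparse instance of size about $k$.

\begin{challenge}
Make one probe of the sparse instance cost about $(n/k)\cdot\min\{k,m/k\}$ probes, without changing the optimum by much.
\end{challenge}

We place its elements at random among $n$ cells. Each vacant cell is put into a few of $F\approx\min\{k,m/k\}$ additional sets, chosen at random. Vacant cells are then cheap to cover, but recognizing one takes about $F$ probes. Only about one cell in $n/k$ is occupied.

\subsection{Comparison to the Most Relevant Prior Work}

\paragraph{Comparison of results.}
The lower bounds in~\cite{IMRVY18} are $\tilde\Omega(m(n/k)^{1/(2\alpha)})$ for small $k$, and $\tilde\Omega(mn/k)$ for approximation factors close to $1$. As evidence for the term $nk$ in~\eqref{eq:upper}, that paper proves an $\Omega(nk)$ bound for verifying a given cover. Theorem~\ref{thm:dense} shows that the terms $nk$ and $mn/k$ are needed for approximation itself. Bogdanov, Obata, and Trevisan~\cite{BOT02} prove linear lower bounds on bounded-degree inputs, including vertex cover. These apply to factors below the integrality gap. Theorem~\ref{thm:sparse} applies far above it, and to the linear program itself.

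In the streaming model, one-pass estimation takes $\tilde\Theta(mn/\alpha^2)$ space~\cite{AKL16}, and the case $p=1$ of Theorem~\ref{thm:stream} recovers this lower bound. Assadi~\cite{Ass17} proves a multi-pass bound of $\tilde\Omega(mn^{1/\alpha})$ for sublogarithmic $\alpha$. Chakrabarti and Wirth~\cite{CW16} determine the best approximation factor for $p$ passes and $\tilde O(n)$ space. To our knowledge, no earlier bound for $p\ge2$ and $\alpha\ge\log n$ exceeds $\tilde O(m+n)$.

\paragraph{Comparison of techniques.}
Encoding pointer chasing by nested sets built from low-degree polynomials is an idea of~\cite{CW16}. In our version one set stores many pointers, which is what takes the bound above $m$. The fact that linear constraints on an expander look uniform to a sublinear algorithm is from~\cite{BOT02}, and constraints given by linear codes were used by Tulsiani~\cite{Tul09}. Behnezhad, Roghani, and Rubinstein~\cite{BRR24} prove an almost quadratic bound for near-exact estimation of maximum matching. They too must handle cycles, and they use a recursive construction in which the algorithm's knowledge shrinks from level to level. We follow that plan with a different mechanism, the combination of noise with exact local uniformity. Padding adjacency lists with dummy entries goes back to~\cite{PR07}.

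\subsection{Related Work}
Lower bounds on the number of $\LOCAL$ rounds for covering problems appear in~\cite{KMW16}. Fleming, Hopkins, and Yoshida~\cite{FHY26} prove sensitivity lower bounds for dominating set at the factor $(1-\varepsilon)\ln\Delta$. See~\cite{MRRS26} for a broader account of LCAs.

\section{Preliminaries}

\subsection{Set Cover and Local Computation Algorithms}

Logarithms are to base $2$. An instance is a bipartite incidence graph between sets and elements, in which every element has a neighbor. Two sets may have the same elements. We write $\lp\le\opt$ for the value of the fractional relaxation.

A \emph{probe} asks for the degree of a set or an element, for one entry of its adjacency list, or whether a given element is in a given set. Algorithms are adaptive, may probe anywhere, and have unlimited computation.

\begin{definition}[LCA]
An LCA for set cover receives a set $S$, has probe access to the instance and access to a shared random string, and says whether $S\in\cC$. Here $\cC$ is a cover that depends only on the instance and the random string. The LCA is $\alpha$-approximate in expectation if $\E|\cC|\le\alpha\cdot\opt$.
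\end{definition}

We bound optima from below by summing the covering constraints of some marked elements.

\begin{observation}\label{obs:marked}
If $w$ elements are marked and every set contains at most $t$ of them, then $\lp\ge w/t$.
\end{observation}

\subsection{From Membership Queries to Adjacency Lists}

It is easier to design instances that are hard for membership queries alone. The next lemma makes the other probes useless.

A \emph{layout} consists of a set of elements partitioned into \emph{groups}, a partition of the groups into \emph{batches}, and a list of set names. Each name $S$ has a nonempty \emph{support}, which is a union of groups, and each group is in some support. A set system \emph{conforms} to the layout if every set is contained in its support. It need not cover all elements.

\begin{lemma}[Completion]\label{lem:complete}
Fix a layout. Every conforming set system has a \emph{completion}, a set cover instance with the following properties.
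\begin{enumerate}
\item[(a)] Each probe to the completion can be answered with at most one membership query to the system.
\item[(b)] If $\kappa$ sets of the system cover all its elements, then the completion has $\opt\le\kappa+(\text{number of batches})$. In any case, $\opt$ is at most twice the number of groups.
\item[(c)] If $w$ elements are marked, and every set and every group contains at most $t$ of them, then the completion has $\lp\ge w/t$.
\item[(d)] The completion has twice as many elements. It has one set for each name, one for each batch, and one for each pair of a name and a group in its support. No set is larger than the largest support or batch. If each group is in at most $f_0$ supports, then $f\le f_0+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each element $e$ a twin $\bar e$. For each set $S$, let $S^+$ consist of $S$ and the twins of the elements of its support that are not in $S$. For each group $g$ in the support of $S$, let $S^-_g$ consist of the elements of $g$ and their twins that are not in $S^+$. Finally, for each batch add a set consisting of the twins of its elements.

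The list of $S^+$ has one position for each $e$ in the support of $S$, and that of $S^-_g$ has one for each $e\in g$. The position holds $e$ or $\bar e$. The lists of $e$ and $\bar e$, for $e\in g$, have one position for each $S$ whose support contains $g$. The position holds $S^+$ or $S^-_g$. The list of $\bar e$ ends with its batch set. So degrees depend only on the layout, and every entry and every incidence is determined by at most one bit ``$e\in S$''. This proves (a) and (d).

For (b), take the sets $S^+$ of the given cover and all batch sets. Also, $S^+$ and $S_g^-$ together cover $g$ and its twins. Part (c) follows from Observation~\ref{obs:marked}, with no twin marked.
\end{proof}

\section{Warmup: A Lower Bound for Streaming Set Cover}\label{sec:warmup}

In this section we prove Theorem~\ref{thm:stream}. The sets arrive one at a time, in the same order in each pass.

\subsection{Pointer chasing}

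Let $Z$ be a finite set. Player $0$ holds $z_1\in Z$. For $1\le i<p$, player $i$ holds a function $h_i:Z\to Z$, and player $p$ holds $h_p:Z\to\{0,1\}$. All inputs are independent and uniform. Put $z_{i+1}=h_i(z_i)$. In each of $p$ rounds the players broadcast $M$ bits each, in the order $p,p-1,\dots,0$. The following bound is standard~\cite{NW93,GM09}, and we include a proof of the form we need.

\begin{lemma}\label{lem:pointer}
If the bit $z_{p+1}$ can be guessed from the transcript with probability at least $2/3$, then $M\ge|Z|/(36p^3)$.
\end{lemma}

\begin{proof}
We may assume that the protocol is deterministic. In round $i$, let player $i-1$ also announce $z_i$. Let $\Pi_i$ be the transcript of the first $i$ rounds. Let $\varepsilon_i$ be the expected total variation distance from uniform of $z_{i+1}$ given $\Pi_i$, so that $\varepsilon_0=0$. Given any prefix of the transcript the inputs are independent, and the conditional law of an input changes only when its owner speaks.

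Fix $i\ge1$, and let $\Pi'$ be the transcript just after player $i$ speaks in round $i$. Let $\delta(z)\in[0,1]$ be the distance from uniform of $h_i(z)$ given $\Pi'$. The law of $h_i$ is the same given $\Pi_i$ as given $\Pi'$. The law of $z_i$ is the same given $\Pi'$ as given $\Pi_{i-1}$. Hence
\[
\varepsilon_i=\E\,\delta(z_i)\le\varepsilon_{i-1}+\frac1{|Z|}\sum_{z\in Z}\E\,\delta(z).
\]
Player $i$ has sent at most $pM$ bits in $\Pi'$, and the values of $h_i$ are independent. So $\sum_z I(h_i(z);\Pi')\le I(h_i;\Pi')\le pM$. By Pinsker's and Jensen's inequalities, $\varepsilon_i\le\varepsilon_{i-1}+\sqrt{pM/|Z|}$. Therefore $1/6\le\varepsilon_p\le p\sqrt{pM/|Z|}$.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Choose a prime $q\in(\beta,2\beta]$, and put
\[
A=\bigl\lfloor n^{1/p}/q^{1+1/p}\bigr\rfloor,\qquad J=\lfloor m/(2p)\rfloor,\qquad Z=[A]\times[J].
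\]
Both $A$ and $J$ are positive by our assumption on $\beta$. Fix distinct polynomials $P_1,\dots,P_J$ over $\Fq$ of degree at most $\log m$. The tokens are the points $\omega\in\Fq$. The \emph{symbol} of a pointer $z=(a,j)$ at $\omega$ is $z[\omega]=(a,P_j(\omega))$.

The elements are the tuples $(\omega,\sigma_1,\dots,\sigma_p)$ with $\sigma_i\in[A]\times\Fq$. There are $q(Aq)^p\le n$ of them. For $j\in[J]$ and $1\le i<p$, define
\begin{align*}
S_0&=\{(\omega,\sigma):\ \sigma_1\ne z_1[\omega]\},\\
S_{i,j}&=\{(\omega,\sigma):\ \text{for some } a,\ \ \sigma_i=(a,P_j(\omega))\text{ and }\sigma_{i+1}\ne h_i(a,j)[\omega]\},\\
S_{p,j}&=\{(\omega,\sigma):\ \text{for some } a,\ \ \sigma_p=(a,P_j(\omega))\text{ and }h_p(a,j)=0\}.
\end{align*}
For each token, add a set consisting of all its elements. There are $1+pJ+q\le m$ sets. Write $z_i=(a_i,j_i)$. Call $S_0,S_{1,j_1},\dots,S_{p,j_p}$ the \emph{correct} sets, and mark the $q$ elements $(\omega,z_1[\omega],\dots,z_p[\omega])$.

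Consider an unmarked element, and let $i$ be the first index with $\sigma_i\ne z_i[\omega]$. The element is in $S_0$ if $i=1$, and in $S_{i-1,j_{i-1}}$ otherwise. If $z_{p+1}=0$, then all marked elements are in $S_{p,j_p}$, and so $\opt\le p+1$.

If $z_{p+1}=1$, then no correct set contains a marked element. A set $S_{i,j}$ with $j\ne j_i$ contains the marked element of $\omega$ only if $P_j(\omega)=P_{j_i}(\omega)$, which holds for at most $\log m$ tokens. Observation~\ref{obs:marked} gives $\lp\ge q/\log m>\alpha(p+1)$.

Player $i\ge1$ can construct the sets $S_{i,j}$, and player $0$ can construct the rest. So the players can run a streaming estimator by broadcasting its memory, and its output determines $z_{p+1}$ with probability at least $2/3$. By Lemma~\ref{lem:pointer}, the memory has at least $AJ/(36p^3)$ bits.
\end{proof}

\section{Analysis of a Noisy Chain of Constraints}\label{sec:chain}

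This section does not involve set cover. Fix integers $r\ge2$ and $s\ge64$, a multiple $W$ of $s$, and a prime $q>2s$. Put
\begin{equation}\label{eq:params}
d=2r-1,\quad \theta=\lceil W^{1/r}\rceil,\quad \rho=\frac1{8s\theta},\quad D=\Bigl\lceil\frac{3\ln W}{\rho}\Bigr\rceil,\quad Q=\Bigl\lfloor\frac{W}{300\,dD s^4}\Bigr\rfloor,
\end{equation}
and assume that $Q\ge1$.

\subsection{The constraints}

There are $W$ tokens. For each \emph{level} $i\in[d]$ we fix $D$ partitions of the tokens into ordered blocks of size $s$. Each block of each of these partitions is a \emph{constraint} of level $i$.

\begin{lemma}\label{lem:expand}
The partitions can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] Every nonempty family of at most $Q$ constraints has a member that shares at most $4$ of its tokens with the other members.
\item[(b)] For every set $X$ of at most $2sQ$ tokens, at most $|X|$ constraints have $3$ or more tokens in $X$.
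\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $dD$ partitions independently and uniformly. We show that, with positive probability,
\begin{equation}\label{eq:expand}
\text{any $t\le3sQ$ constraints together contain at least $(s-2)t$ tokens.}
\end{equation}
Fix $t$ constraints and reveal their $st\le W/2$ entries one at a time. Each entry is uniform over at least $W/2$ tokens, so it repeats an earlier entry with probability at most $2st/W$. The probability of $2t$ or more repeats is at most $\binom{st}{2t}(2st/W)^{2t}\le(\mathrm{e}s^2t/W)^{2t}$. There are at most $(\mathrm{e}\,dDW/(st))^t$ families of size $t$. The product of these bounds is
\[
\bigl(\mathrm{e}^3dDs^3t/W\bigr)^t\le(\mathrm{e}^3/100)^t<4^{-t},
\]
and the sum over $t\ge1$ is less than $1$. Fix partitions satisfying~\eqref{eq:expand}.

For (a), suppose that $u$ tokens are in exactly one of the $t$ members. Then $(s-2)t\le u+(st-u)/2$, so $u\ge(s-4)t$. For (b), any $|X|+1$ such constraints would together contain at most $|X|+(s-3)(|X|+1)<(s-2)(|X|+1)$ tokens, contradicting~\eqref{eq:expand}.
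\end{proof}

These partitions are known to the algorithm. The \emph{variables} are the pairs $(i,\omega)$, where $0\le i\le d$ is the \emph{layer} and $\omega$ is a token. A constraint $c=(\omega_1,\dots,\omega_s)$ of level $i$ has the $2s$ variables
\[
(i-1,\omega_1),\dots,(i-1,\omega_s),\ (i,\omega_1),\dots,(i,\omega_s).
\]
For an assignment $x$ of values in $\Fq$ to all variables, $x|_c\in\Fq^{2s}$ lists the values of these variables.

Let $\RS\subseteq\Fq^{2s}$ be the Reed--Solomon code obtained by evaluating the polynomials of degree at most $11$ at $2s$ fixed distinct points. Any $12$ coordinates of a uniform codeword are uniform in $\Fq^{12}$. Distinct codewords agree in at most $11$ coordinates. The all-ones vector is a codeword.

\begin{definition}[The chain problem]\label{def:chain}
For $b\in\{0,1\}$, the distribution $\cD_b$ is sampled as follows, with all choices independent.
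\begin{enumerate}
\item Choose the assignment $x$ uniformly, and put $y(\omega)=x(d,\omega)+b$.
\item Give each constraint a \emph{status}: live with probability $\rho$, and dead otherwise.
\item A live constraint $c$ gets the \emph{label} $\ell_c=x|_c+P_c$, where $P_c$ is uniform in $\RS$. A dead constraint gets a uniform label $\ell_c\in\Fq^{2s}$.
\end{enumerate}
A \emph{query} returns one label $\ell_c$, one value $x(0,\omega)$, or one value $y(\omega)$. The goal is to find $b$.
\end{definition}

The rest of this section proves the following.

\begin{theorem}\label{thm:chain}
If an algorithm makes at most $Q$ queries, then its acceptance probabilities under $\cD_0$ and $\cD_1$ differ by at most $1/100$.
\end{theorem}

By averaging, we may assume that the algorithm is deterministic.

\subsection{Most labels are uniform}

We first move the bit $b$ to the middle of the chain. Put $z(i,\omega)=x(i,\omega)$ for $i<r$, and $z(i,\omega)=x(i,\omega)+b$ for $i\ge r$. Then $z$ is uniform under both distributions, and the values that can be queried are those of $z$ on layers $0$ and $d$. For a constraint of level above $r$, the vectors $x|_c$ and $z|_c$ differ by a codeword, which can be absorbed into $P_c$. So the label of a live constraint is
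\begin{equation}\label{eq:label}
\ell_c=\begin{cases}z|_c+P'_c&\text{if the level of $c$ is not $r$},\\ z|_c+P'_c-b\cdot(0^s,1^s)&\text{if the level of $c$ is $r$},\end{cases}
\end{equation}
where the $P'_c$ are independent uniform codewords. By the \emph{private randomness} of $c$ we mean $P'_c$ if $c$ is live, and $\ell_c$ if it is dead.

Let $K$ be a set of variables. Let $X_i(K)$ be the set of tokens $\omega$ such that $(i-1,\omega)\in K$ or $(i,\omega)\in K$. A constraint of level $i$ is \emph{exposed by $K$} if at least $3$ of its tokens are in $X_i(K)$.

\begin{lemma}\label{lem:uniform}
Fix $b$, a set $K$ of variables, and a family $T$ of at most $Q$ constraints, none of them exposed by $K$. Condition on all statuses, on $z|_K$, and on the private randomness of all constraints outside $T$. Then the labels of $T$ are independent and uniform.
\end{lemma}

\begin{proof}
We use induction on $|T|$. Let $c\in T$ be given by Lemma~\ref{lem:expand}(a). Call a variable of $c$ \emph{free} if it is not in $K$ and is not a variable of another member of $T$. At most $2+4$ tokens of $c$ carry a variable of $c$ that is not free. So at most $12$ variables of $c$ are not free.

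Condition further on $z$ outside the free variables of $c$, and on the private randomness of $T\setminus\{c\}$. This fixes the other labels of $T$. If $c$ is dead, its label is uniform. If $c$ is live, then $P'_c$ makes the coordinates that are not free jointly uniform. Given $P'_c$, the free variables make the remaining coordinates uniform. Thus $\ell_c$ is uniform and independent of the other labels of $T$. The induction hypothesis applies to $T\setminus\{c\}$.
\end{proof}

\subsection{A more generous oracle}

We answer the queries by Algorithm~\ref{alg:oracle}, which reveals more than was asked. It keeps a set $K$ of \emph{known} variables, initially empty. Initially no constraint is \emph{inspected}. The loop looks only at statuses and at the set $K$, and values are revealed only after the loop ends.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\If{the query is for a label $\ell_c$}
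  \State reveal $\ell_c$
\Else
  \State add the queried variable to $K$
  \While{some uninspected constraint is exposed by $K$}
    \State inspect the first such constraint $c$ in a fixed order, and reveal its status
    \If{$c$ is live}
      \If{$c$ has level $r$, or is the $Q$-th live constraint inspected}
        \State \textbf{abort}
      \EndIf
      \State add all variables of $c$ to $K$
    \EndIf
  \EndWhile
  \State reveal $z|_K$
\EndIf
\end{algorithmic}
\caption{Answering one query.}
\label{alg:oracle}
\end{algorithm}

A \emph{view} is the record of everything revealed after some number of queries have been fully answered without an abort.

\begin{lemma}\label{lem:view}
Every view has the same probability under $\cD_0$ and $\cD_1$. Given a view, the uninspected constraints are live independently, each with probability $\rho$.
\end{lemma}

\begin{proof}
A view determines the set $K$, the inspected constraints, and the queried constraints. Each action of the algorithm and of the oracle is determined by what was revealed earlier. So the view occurs exactly when the input agrees with it on $z|_K$, on the statuses of the inspected constraints, and on the queried labels.

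Condition on any choice of all statuses that agrees with the view. The values $z|_K$ agree with the view with probability $q^{-|K|}$.

Next consider a constraint that is both queried and inspected. Either it is dead, or it is live, has all its variables in $K$, and is not of level $r$. By~\eqref{eq:label}, its label is a function of $z|_K$ and its private randomness. It therefore contributes a factor that depends only on the view.

The remaining queried constraints form a family $T$ of size at most $Q$. None of them is exposed by $K$, since the loop has ended. By Lemma~\ref{lem:uniform} they contribute the factor $q^{-2s|T|}$.

The product of these factors depends neither on $b$ nor on the statuses of the uninspected constraints. Both claims follow.
\end{proof}

\subsection{The oracle rarely aborts}

\begin{lemma}\label{lem:abort}
Under either distribution, the oracle aborts with probability at most $2/(5s)$.
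\end{lemma}

\begin{proof}
Consider the state when the algorithm finishes or the oracle aborts. Let $I_i$ be the number of inspected constraints of level $i$, and let $L_i$ be the number of live ones among them. Put $L_0=L_{d+1}=0$.

Only statuses are revealed inside the loop. So by Lemma~\ref{lem:view}, each inspection finds a live constraint with probability exactly $\rho$, given everything revealed before it. Hence
\begin{equation}\label{eq:thin}
\E L_i=\rho\,\E I_i .
\end{equation}

Let $Q_1$ and $Q_d$ be the numbers of queries to layers $0$ and $d$, and put $Q_i=0$ for $1<i<d$. A token enters $X_i(K)$ only through one of the $Q_i$ queries, or through a live constraint of level $i-1$, $i$, or $i+1$. Since $\sum_iL_i\le Q$, we have $|X_i(K)|\le sQ+Q\le2sQ$. Every inspected constraint is exposed by $K$, so Lemma~\ref{lem:expand}(b) gives
\begin{equation}\label{eq:spread}
I_i\le|X_i(K)|\le s(L_{i-1}+L_i+L_{i+1})+Q_i .
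\end{equation}

Give level $i$ the weight $w_i=\theta^{\min\{i,\,d+1-i\}}$, and let $\Phi=\sum_{i=1}^d w_i\,\E L_i$. Adjacent weights differ by a factor of at most $\theta$, and $w_1=w_d=\theta$. Combining~\eqref{eq:thin} and~\eqref{eq:spread},
\[
\Phi\le3\rho s\theta\,\Phi+\rho\theta Q=\frac38\,\Phi+\frac{Q}{8s}.
\]
Thus $\Phi\le Q/(5s)$. An abort implies $L_r\ge1$ or $\sum_iL_i=Q$. Since $w_r=\theta^r\ge W\ge Q$ and all weights are at least $1$, Markov's inequality bounds the probability of each event by $\Phi/Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By Lemma~\ref{lem:view}, the probability that the algorithm accepts and the oracle does not abort is the same under both distributions. By Lemma~\ref{lem:abort}, the acceptance probabilities differ by at most $2/(5s)<1/100$.
\end{proof}

\section{Designing the Sparse Instance}\label{sec:sparse}

\subsection{The core system}

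Let $W$ be a large power of two, and suppose that $\alpha=W^{o(1)}$. Let $s$ be the least power of two that is at least $\alpha\log^4W$. Let $q$ be a prime in $(2s,4s]$, and let $r=\lceil\sqrt{\log W/\log s}\,\rceil$. As $\log s=o(\log W)$, we have $r\ge2$, and $s$ divides $W$. In addition to~\eqref{eq:params}, put
\[
f_0=2+dDq^{12},\qquad \Delta_0=sq^{d+1},\qquad \kappa=401\,d\ln W\cdot\frac Ws,\qquad t=3\log W .
\]
Each of $\log s$, $\log\theta$, and $r\log q$ is $O(\lambda(W))$. Therefore
\begin{equation}\label{eq:small}
f_0,\ \Delta_0,\ W/Q\ \le\ 2^{O(\lambda(W))}=W^{o(1)} .
\end{equation}
Since $d=O(\log W)$, we also have $\alpha\kappa=O(W/\log^2W)$. So for large $W$,
\begin{equation}\label{eq:gap}
\frac W{2t}>\alpha\cdot2\kappa .
\end{equation}

From an input of the chain problem we build the \emph{core system}. Its elements are the $n_0=Wq^{d+1}$ tuples $(\omega,\sigma_0,\dots,\sigma_d)$, where $\omega$ is a token and $\sigma_i\in\Fq$. Fix a partition $\cB$ of the tokens into $W/s$ blocks of size $s$. There are three kinds of sets.
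\begin{itemize}
\item For each $B\in\cB$, the \emph{start set} $\{(\omega,\sigma):\ \omega\in B,\ \sigma_0\ne x(0,\omega)\}$.
\item For each $B\in\cB$, the \emph{end set} $\{(\omega,\sigma):\ \omega\in B,\ \sigma_d=y(\omega)\}$.
\item For each constraint $c=(\omega_1,\dots,\omega_s)$ of level $i$ and each $P\in\RS$, the set
\[
S_{c,P}=\{(\omega_a,\sigma):\ a\in[s],\ \sigma_{i-1}=u_a,\ \sigma_i\ne u'_a\},
\]
where $(u_1,\dots,u_s,u'_1,\dots,u'_s)=\ell_c-P$.
\end{itemize}
The \emph{support} of a set consists of all $\Delta_0$ elements of its $s$ tokens, and does not depend on the input. Each element is in exactly $f_0$ supports. One query to the chain decides whether a given element is in a given set.

We mark the $W$ elements $(\omega,x(0,\omega),\dots,x(d,\omega))$.

\subsection{The gap in the optimum}

\begin{lemma}\label{lem:gap}
Let $W$ be large. Under $\cD_0$, with probability at least $0.98$, at most $\kappa$ sets cover the core system. Under $\cD_1$, with probability at least $0.98$, every set contains at most $t$ marked elements.
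\end{lemma}

\begin{proof}
Call $S_{c,P}$ \emph{correct} if $c$ is live and $P=P_c$. For a correct set, $(u,u')=x|_c$.

\emph{The case $b=0$.} Each token is in $D$ constraints of each level. So, except with probability $dW(1-\rho)^D\le d/W^2\le0.01$, every token is in a live constraint of every level. The expected number of live constraints is $\rho\,dDW/s\le4d\ln W\cdot W/s$. With probability at least $0.99$ their number is at most $400\,d\ln W\cdot W/s$.

Suppose both events hold. Take all start sets, end sets, and correct sets, which are at most $\kappa$ in total. The end sets cover the marked elements, since $y(\omega)=x(d,\omega)$. For an unmarked element $(\omega,\sigma)$, let $i$ be the first index with $\sigma_i\ne x(i,\omega)$. If $i=0$, the element is in a start set. Otherwise it is in the correct set of any live constraint of level $i$ that contains $\omega$.

\emph{The case $b=1$.} Start sets, end sets, and correct sets now contain no marked element. Any other set $S_{c,P}$, with $c$ of level $i$, contains the marked element of $\omega_a$ only if $u_a=x(i-1,\omega_a)$. If $c$ is live, this says that $P$ and $P_c$ agree in coordinate $a$, which happens for at most $11\le t$ indices. If $c$ is dead, then $u$ is uniform and independent of $x$. The probability of $t$ or more agreements is then at most $\binom st q^{-t}\le2^{-t}=W^{-3}$. There are at most $Wf_0\le W^2$ sets, so a union bound finishes the proof.
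\end{proof}

\subsection{Probe complexity}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $W$ be the largest power of two that is at most $N/2^{C\lambda(N)}$, for a large constant $C$. Then $W=N^{1-o(1)}$, so $\alpha=W^{o(1)}$. Apply Lemma~\ref{lem:complete} to the core system, with one group for each token and one batch for each block of $\cB$. The completion has $\Delta\le\Delta_0$ and $f\le f_0+1$. Its size is at most $2n_0(f_0+1)$, which is at most $N$ by~\eqref{eq:small}.

Each group has one marked element. By Lemmas~\ref{lem:complete} and~\ref{lem:gap}, under $\cD_0$ we have $\opt\le\kappa+W/s\le2\kappa$ with probability at least $0.98$. Under $\cD_1$ we have $\lp\ge W/t$ with probability at least $0.98$.

Run an $\alpha$-estimator on the completion, and accept if its output is at most $2\alpha\kappa$. By~\eqref{eq:gap}, we accept with probability at least $2/3-0.02$ under $\cD_0$, and at most $1/3+0.02$ under $\cD_1$. Each probe costs at most one query to the chain. By Theorem~\ref{thm:chain}, the estimator makes more than $Q=N/2^{O(\lambda(N))}$ probes.
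\end{proof}

\begin{remark*}
The proof also works with a constant $r$. For $\alpha=\poly\log N$ and any constant $\varepsilon>0$, it then gives a lower bound of $N^{1-\varepsilon}$ probes on instances with $\Delta=\poly\log N$ and $f\le N^\varepsilon$.
\end{remark*}

\section{General Instances}\label{sec:dense}

In this section we prove Theorem~\ref{thm:dense}. Write $\lambda=\lambda(n)$. Let $W$ be the largest power of two that is at most $k/2^{C\lambda}$, and build the core system of Section~\ref{sec:sparse}. This is possible because $W=n^{\Omega(1)}$, and so $\alpha=W^{o(1)}$. By~\eqref{eq:small}, we can choose the constant $C$ so that
\begin{equation}\label{eq:fit}
3000\,n_0f_0\le k .
\end{equation}
Let $F$ be the largest power of two that is at most $\min\{W/s,\ m/k\}$, and let $R=\lfloor n/(2000n_0)\rfloor$. Then $F,R\ge1$, and $F$ divides $n_0$.

\subsection{The scattered system}

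The elements of the new system are called \emph{cells}. There are $n_0/F$ \emph{pools} of cells. Each pool consists of $1000F$ groups of $R$ cells, so it has $n'=1000FR$ cells. Assign $F$ core elements to each pool in a fixed way.

Place each core element $e$ in an independent uniform cell $\pi(e)$ of its pool. A cell is \emph{vacant} if nothing is placed in it. There are two kinds of sets.
\begin{itemize}
\item Each core set $S$ gives the set $\pi(S)$. Its support is the union of the pools to which the elements in the support of $S$ are assigned.
\item There are $F$ \emph{sweepers}, each supported on all cells. For each pair of a cell and a sweeper, flip an independent coin that shows heads with probability $\min\{1,\,2\ln n/F\}$. The sweeper contains the cell if the coin shows heads and the cell is vacant.
\end{itemize}
Our instance is the completion of this system, with all groups in one batch.

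It has $2000\,n_0R\le n$ elements. There are $1000\,n_0$ groups, each in at most $F(f_0+1)$ supports. By Lemma~\ref{lem:complete}(d) and~\eqref{eq:fit}, the number of sets is at most
\[
Wf_0+F+1+1000\,n_0F(f_0+1)\le3000\,n_0f_0F\le kF\le m .
\]

\subsection{The gap in the optimum}

\begin{lemma}\label{lem:gap2}
Let $n$ be large. Under $\cD_b$, with probability at least $0.97$, the instance satisfies $W/(2s)\le\opt\le k$, and in addition $\opt\le2\kappa$ if $b=0$, and $\lp\ge W/(2t)$ if $b=1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:complete}(b), $\opt\le2000\,n_0\le k$ always holds.

Call a marked core element \emph{alone} if no other core element is placed in its group. Each one is alone with probability at least $1-1/1000$. By Markov's inequality, at least $W/2$ are alone with probability at least $0.998$. Mark their cells. A group contains at most one marked cell, and a sweeper contains none. The set $\pi(S)$ contains a marked cell $\pi(e)$ only if $e\in S$. A core set contains at most $s$ marked elements, so Lemma~\ref{lem:complete}(c) gives $\opt\ge W/(2s)$. If $b=1$ and the event of Lemma~\ref{lem:gap} holds, it gives $\lp\ge W/(2t)$.

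With probability at least $1-1/n$, every cell has a coin that shows heads. The sweepers then cover all vacant cells. If $b=0$ and the event of Lemma~\ref{lem:gap} holds, then at most $\kappa$ sets $\pi(S)$ cover the other cells. Hence $\opt\le\kappa+F+1\le2\kappa$.
\end{proof}

\subsection{Probe complexity}

\begin{lemma}\label{lem:simulate}
An algorithm that makes at most $Q'$ probes to the instance can be simulated, on every input of the chain problem, with an expected number of queries at most
\[
4f_0(\Delta_0+2\ln n)\,Q'/n' .
\]
\end{lemma}

\begin{proof}
The simulator samples $\pi$ and the coins itself. By Lemma~\ref{lem:complete}(a), it has to answer at most $Q'$ membership queries to the scattered system. We may assume that they are distinct.

A \emph{guess} is a test of the form ``is $\pi(e)=v$?'', and $e$ is \emph{found} once a guess about it succeeds. The simulator will use $\pi$ only through guesses.
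\begin{itemize}
\item To decide whether a cell $v$ is in $\pi(S)$, it makes the guess $\pi(e)=v$ for each of the $\Delta_0$ elements $e$ in the support of $S$. For each success it learns whether $e\in S$, by one query to the chain unless it has made that query before.
\item To decide whether $v$ is in a sweeper, it looks at their coin. On tails the answer is no. On heads it tests whether $v$ is vacant by $F$ guesses, one for each core element assigned to the pool of $v$.
\end{itemize}
A coin that has not been looked at is independent of the past. So the total number $G$ of guesses satisfies $\E G\le(\Delta_0+2\ln n)Q'$.

Given the past, the position of an element that has not been found is uniform over the cells of its pool that have not been guessed for it. So each of the first $n'/2$ guesses about an element finds it with probability at most $2/n'$. At most $2G/n'$ elements receive more than $n'/2$ guesses. The expected number of elements found is therefore at most $4\,\E G/n'$. Each of them is in $f_0$ supports, and so causes at most $f_0$ queries to the chain.
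\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The promise is $W/(2s)\le\opt\le k$, and $W/(2s)=k/2^{O(\lambda)}$. Suppose that under this promise an $\alpha$-estimator makes at most
\[
Q'=\frac{Q\,n'}{400f_0(\Delta_0+2\ln n)}
\]
probes. Simulate it by Lemma~\ref{lem:simulate}, and accept if its output is at most $2\alpha\kappa$. Stop and reject if it would exceed $Q'$ probes, or if the simulation would exceed $Q$ queries. By Markov's inequality the latter has probability at most $0.01$.

By Lemma~\ref{lem:gap2} and~\eqref{eq:gap}, we accept with probability at least $2/3-0.04$ under $\cD_0$, and at most $1/3+0.03$ under $\cD_1$. This contradicts Theorem~\ref{thm:chain}.

It remains to estimate $Q'$. We have $n'\ge nF/(4n_0)$, so~\eqref{eq:small} gives $Q'\ge nF/2^{O(\lambda)}$. Finally, $F\ge\min\{k,m/k\}/2^{O(\lambda)}$.
\end{proof}

\section{Proofs of the Corollaries}\label{sec:cor}

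\begin{proof}[Proof of Corollary~\ref{cor:lca}]
By Markov's inequality, the cover $\cC$ of the LCA has size at most $10\alpha\cdot\opt$ with probability at least $0.9$. A completion has no empty sets, so $m\le nf$ and $|\cC|\ge n/\Delta\ge m/(\Delta f)$. By the Chernoff bound, querying $O(\Delta f)$ uniform sets determines $|\cC|$ within a factor of $2$ with probability at least $0.9$. Doubling this value gives a $40\alpha$-estimator that makes $O(\Delta f)$ LCA queries. Now apply Theorem~\ref{thm:sparse}, whose instances have $\Delta f\le2^{O(\lambda(N))}$.
\end{proof}

\paragraph{Dominating set.}
Dominating set is a special case of set cover with $m=n$. In the other direction we use the usual reduction. Take the incidence graph of an instance, and add one vertex adjacent to all sets. A cover together with this vertex is a dominating set. Conversely, a dominating set yields a cover if we drop the new vertex and replace each chosen element by a set that contains it. So the domination number is $\opt$ or $\opt+1$, and an $\alpha$-approximation of it gives a $2\alpha$-estimator. Each degree, neighbor, or pair probe to the graph costs at most one probe to the instance. A stream of sets gives a stream of the edges.

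\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bounds follow from~\eqref{eq:upper}, since $m\le n\sqrt m$. For the lower bound, apply Theorem~\ref{thm:dense} with $k=\lfloor\sqrt m\rfloor$. For dominating set, apply it with $\lfloor(n-1)/2\rfloor$ elements and as many sets, and use the reduction above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semi}]
Use the same reduction with Theorem~\ref{thm:stream}. If $p\le c\log n/\log\log n$, then $\beta=\poly\log n$, while $n^{1/(p+1)}\ge(\log n)^{1/(2c)}$. For a small enough constant $c$, the hypothesis of the theorem holds and its bound exceeds the available memory.
\end{proof}

\end{document}
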